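# The stability time of periodic gravity water waves with constant vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two-dimensional periodic gravity waves in infinite depth, with constant vorticity $\gamma$ and no surface tension. For every $\gamma$ outside a set of Hausdorff dimension zero, we prove by an iterated modified energy that data of size $\epsilon$ in a high Sobolev norm remain of size $\epsilon$ for a time $\epsilon^{-4}$. The time previously known was $\epsilon^{-2}$. For the same values of $\gamma$ we show that the exponent $4$ is optimal, so almost global stability fails.

## 1 Introduction

An incompressible fluid with constant vorticity $\gamma$ fills the region $y<\eta(t,x)$, where $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$. Its velocity is $(-\gamma y,0)+\nabla\phi$, where $\phi$ is harmonic and $\nabla\phi\to0$ as $y\to-\infty$. Let $\psi$ and $(V,B)$ be the traces of $\phi$ and $\nabla\phi$ on the surface, and let $G(\eta)\psi=B-\eta_xV$. With gravity equal to one, the free boundary Euler equations become [9, 17]

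$$
\begin{aligned}
\eta_t&=G(\eta)\psi+\gamma\eta\eta_x,\\
\psi_t&=-\eta-\tfrac12\psi_x^2+\tfrac12(1+\eta_x^2)B^2+\gamma\eta\psi_x+\gamma\partial_x^{-1}G(\eta)\psi .
\end{aligned}\tag{1}
$$

Here $\eta$ has zero mean, and $\psi$ is defined modulo constants and identified with its representative of zero mean. The size of a solution is measured by

$$\mathcal H_s=\|\eta\|_{H^{s+1}}+\|(V,B)\|_{H^{s+1/2}}.$$

Local theory keeps data of size $\epsilon$ of that size for a time $\epsilon^{-1}$. Our goal is to find the true length of this time for a typical vorticity.

### 1.1 Previous results on long time existence

For $\gamma=0$ the time $\epsilon^{-2}$ goes back to Wu [18] and Hunter, Ifrim and Tataru [12]. Berti, Feola and Pusateri [2] reached $\epsilon^{-3}$, using the integrability of the quartic normal form; see also [11]. Longer times for restricted data are studied in [19].

Surface tension gives much more. For almost every value of it, solutions remain of size $\epsilon$ for a time $\epsilon^{-M}$, for any $M$. This is due to Berti and Delort [1] for even irrotational waves, and to Berti, Maspero and Murgante [4] for general waves with constant vorticity.

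For pure gravity waves with $\gamma\ne0$, the best bound we know for general small data is the time $\epsilon^{-2}$ of Ifrim and Tataru [13]. Berti, Franzoi and Maspero [3] constructed quasi-periodic waves for most $\gamma$. Recently Langella, Maspero, Murgante and Terracina [14] proved that Sobolev norms can grow when $\gamma^2$ is rational and nonzero, on a time scale $\epsilon^{-2}\log(1/\epsilon)$ with $\epsilon$ the amplitude. They note that better stability is expected when $\gamma^2$ is irrational. This leaves open how much better it is, and whether $\gamma$ can play the role that surface tension plays in [1, 4].

### 1.2 Diophantine vorticities and main results

We assume the following.

**(D)** For every $d$ there are $c,\tau>0$ such that $|P(\gamma)|\ge cH^{-\tau}$ for every nonzero integer polynomial $P$ of degree at most $d$ and height at most $H$.

Condition (D) says that $\gamma$ is transcendental and is not a $U$-number in the sense of Mahler. It fails only on a set of Hausdorff dimension zero, and it holds for $\gamma=e$ and $\gamma=\pi$; see [7].

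**Theorem 1.** *Assume* (D). *There is $s_0$ such that for every $s\ge s_0$ there are $\epsilon_0,c,C>0$ with the following property. If smooth data satisfy $\mathcal H_s(0)\le\epsilon\le\epsilon_0$, then* (1) *has a smooth solution for $|t|\le c\epsilon^{-4}$, and $\mathcal H_s(t)\le C\epsilon$ on this interval.*

The second result shows that this time cannot be improved.

**Theorem 2.** *Assume* (D). *There are $s_1$ and $\delta>0$ such that for every $s\ge s_1$ there are $\epsilon_0,C>0$ with the following property. If $\epsilon\le\epsilon_0$ and $2\le K\le\epsilon^{-\delta s}$, then* (1) *has a smooth solution on an interval $[0,T]$ with*

$$\mathcal H_s(0)\le\epsilon,\qquad \mathcal H_s(T)=K\epsilon,\qquad T\le C\epsilon^{-4}\log K .$$

Thus, for large fixed $K$, the shortest time in which a solution can pass from size $\epsilon$ to size $K\epsilon$ is comparable to $\epsilon^{-4}$. For $s>1/\delta$, arbitrarily small data reach arbitrarily large norms. Theorem 2 does not assert that singularities form.

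### 1.3 Main ideas of the proofs

#### 1.3.1 Strategy for Theorem 1: iterated normal forms

We adapt the method of Castro, Córdoba and Zheng [8], who obtained a lifespan $\epsilon^{-4}$ for homogeneous solutions of the SQG equation. They correct the Sobolev energy three times, within a class of multilinear forms that loses no derivatives, and remove the trivial four-wave resonances by parity. Related classes appear in Delort's work [10].

Two features of water waves require changes. The problem is a system with a quasilinear term of order $1/2$, so it must first be symmetrized. Also, there are small divisors. Under (D) they cost only powers of the third largest frequency, up to five waves. We obtain the required structure of the symbols from asymptotic expansions, and read off their order afterwards from a single commutator estimate.

#### 1.3.2 Strategy for Theorem 2: a resonant surface drift

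The two linear frequencies attached to a positive wavenumber always add up to $\gamma$. Hence two such pairs of waves produce a stationary pattern of size $\epsilon^4$, whatever $\gamma$ is. This resonance is of the type called super-action preserving in [4]. We show that the pattern appears in the drift of the surface particles, because its coefficient, an algebraic function of $\gamma$, has a pole. For suitable amplitudes it traps particles and compresses the surface exponentially. A short wave placed there moves to higher frequencies.

The idea that a resonant transport term causes growth is due to [16, 14]. Converting Lagrangian deformation into norm growth by a high-frequency perturbation is in the spirit of Bourgain and Li [6].

### 1.4 Outline of the paper

Section 2 reduces (1) to one complex equation. Section 3 studies the resonances and Section 4 the multilinear forms. Theorems 1 and 2 are proved in Sections 5 and 6.

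## 2 The equation of motion

We use three known facts. Throughout, analytic means real analytic.

**(A)** There are $r_0,\rho_0$ such that smooth data in the interior of $\mathcal B=\{\|(\eta,\psi)\|_{H^{r_0}}\le\rho_0\}$ generate a unique smooth solution, which continues as long as it stays in $\mathcal B$ [13]; see also [14].

**(B)** For every $r$ there is $r'$ such that $V$, $B$ and the right side of (1) are analytic maps from a neighbourhood of $0$ in $H^{r'}$ to $H^r$ [5].

**(C)** The energy $\frac12\int(\psi G(\eta)\psi+\eta^2-\gamma\eta^2\psi_x+\frac{\gamma^2}3\eta^3)\,dx$ is conserved [17].

We increase $r_0$ and decrease $\rho_0$ so that on $\mathcal B$ the maps in (B) are analytic into $H^1$, and the energy is comparable to $\|\eta\|_{L^2}^2+\|\psi\|_{H^{1/2}}^2$.

### 2.1 Holomorphic coordinates

We derive a version of the equations of [13]. Let $Z(t,\alpha)$ be the boundary value of a conformal map from the lower half plane onto the fluid, with $Z-\alpha$ periodic and bounded. Put

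$$J=1/Z_\alpha=1+Y,\qquad R=(V-iB)\circ\operatorname{Re}Z,\qquad w=\bar R-\gamma\operatorname{Im}Z .$$

Then $Y$ and $R$ have only negative frequencies, and $w$ is the complex velocity. For large $s$,

$$\mathcal H_s\approx\|Y\|_{H^s}+\|R\|_{H^{s+1/2}}\tag{2}$$

when $\mathcal H_s$ is small. Indeed, up to a translation, $f=\operatorname{Re}Z-\alpha$ is the Hilbert transform of $\eta(\alpha+f)$. This fixed point problem is a contraction, for the $L^2$ distance, on a ball of radius $C\|\eta\|_{H^{s+1}}$ in $H^{s+1}$. Composition with $\alpha+f$ and with its inverse is bounded on $H^{s+1}$ and $H^{s+1/2}$, and (2) follows.

Write the material derivative as $D_t=\partial_t+b\partial_\alpha$. We translate $\alpha$ at each time so that the real function $b$ has zero mean. The surface moves with the fluid and the pressure is constant on it. Hence $D_tZ=w$ and $D_t\bar w=i-iAJ$ for a real function $A$, which gives

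$$D_tY=J(b_\alpha-Jw_\alpha),\qquad D_tR=i-iAJ-\gamma\operatorname{Im}R.\tag{3}$$

Let $\Pi_+,\Pi_0,\Pi_-$ project on positive, zero and negative frequencies. Since $b=wJ-Z_tJ$ and $Z_tJ$ has no positive frequencies,

$$b=2\operatorname{Re}\Pi_+(wJ).\tag{4}$$

Multiply the second equation in (3) by $iZ_\alpha$ and use $bZ_\alpha=w-Z_t$. Modulo negative frequencies, the result is $A=1+iwR_\alpha-\frac\gamma2\bar RZ_\alpha$. Since $A$ is real,

$$A=1+\operatorname{Re}(2\Pi_++\Pi_0)\big(iwR_\alpha-\tfrac\gamma2\bar RZ_\alpha\big).\tag{5}$$

The mean of $\operatorname{Im}Z$ does not affect (3)–(5), so we may replace $\operatorname{Im}Z$ by $\operatorname{Im}\partial_\alpha^{-1}(1/J-1)$. After applying $\Pi_-$ to (3), we have a closed system for $(Y,R)$. Its vector field anticommutes with the involution $\iota f(\alpha)=\overline{f(-\alpha)}$, which conjugates Fourier coefficients.

### 2.2 Symmetrization

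We use the paraproduct $T_ah=\sum_{2|l|<|k|}\hat a(l)\hat h(k)e^{i(k+l)\alpha}$, which preserves the sign of frequencies. Young's inequality for Fourier series gives the following standard bounds.

* If $a,a'\in H^3$, then $T_a$ has order $0$ and $T_aT_{a'}-T_{aa'}$ has order $-1$. The commutator of $T_a$ with a Fourier multiplier whose symbol has order $d$ has order $d-1$.
* For $r\ge0$, $\|ah-T_ah\|_{H^r}\lesssim\|a\|_{H^r}\|h\|_{H^1}$.
* If $h$ has no positive frequencies, then $\|(\Pi_++\Pi_0)(ah)\|_{H^r}\lesssim\|a\|_{H^r}\|h\|_{H^1}$. The same holds with the signs reversed.

Set $\kappa=\gamma^2/4$ and $\Omega(k)=\sqrt{|k|+\kappa}+\frac\gamma2\operatorname{sgn}k$.

**Proposition 1.** *Let $s\ge4$. There is an analytic diffeomorphism $(Y,R)\mapsto v$, from a neighbourhood of $0$ in $\Pi_-H^s\times\Pi_-H^{s+1/2}$ to a neighbourhood of $0$ among complex $H^s$ functions of zero mean, such that*

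$$v_t=-i\Omega(D)v+\mathcal N(v),\qquad \mathcal N(v)=-T_bv_\alpha-iT_a|D|^{1/2}v+\mathcal R(v).\tag{6}$$

*The maps $a,b,\mathcal R$ are analytic from $H^s$ to $H^s$. The functions $a,b$ are real and vanish at $v=0$, and $\mathcal R$ vanishes to second order. Moreover $\mathcal N(\iota v)=-\iota\mathcal N(v)$.*

*Proof.* Write $O(H^r)$ for an analytic function of $(Y,R)\in H^s\times H^{s+1/2}$ with values in $H^r$. We have $\operatorname{Im}Z=O(H^{s+1})$, so the third bound above shows that $b$ and $A$ are $O(H^{s+1/2})$. The same bound, applied to

$$\partial_\alpha\Pi_+(\bar RJ)=\bar R_\alpha J-(\Pi_-+\Pi_0)(\bar R_\alpha J)+\Pi_+(\bar RJ_\alpha)$$

and to $\Pi_+(J\operatorname{Im}Z)$, gives $b_\alpha=\bar R_\alpha J+R_\alpha\bar J+O(H^s)$. Since $R_\alpha=-i|D|R$, system (3) becomes

$$Y_t+T_bY_\alpha=-iT_{|J|^2}|D|R+O(H^s),\qquad R_t+T_bR_\alpha=-iT_AY+O(H^{s+1/2}).$$

Let $q=\sqrt A/|J|$, $c=\sqrt A\,|J|$ and $\tilde Y=T_qY$. Then $q_t=O(H^{s-1})$, $q|J|^2=c$ and $A=cq$. Therefore

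$$\tilde Y_t+T_b\tilde Y_\alpha=-iT_c|D|R+O(H^s),\qquad R_t+T_bR_\alpha=-iT_c\tilde Y+O(H^{s+1/2}).$$

Define $v_\pm=\tilde Y+\lambda_\pm(D)R$, where $\lambda_\pm(k)=\pm\sqrt{|k|+\kappa}-\gamma/2$. It follows that

$$\partial_tv_\pm+T_b\partial_\alpha v_\pm=\mp iT_c|D|^{1/2}v_\pm+O(H^s).$$

The linear part of (3) is $Y_t=-i|D|R$, $R_t=-iY+i\gamma R$. As $\lambda_\pm^2+\gamma\lambda_\pm=|k|$, the linear part of the equation for $v_\pm$ is $-i\lambda_\pm(D)v_\pm$.

Take $v=v_++\overline{v_-}$ and $a=c-1$. The map $(Y,R)\mapsto v$ is analytic, commutes with $\iota$, and has invertible differential at $0$. The inverse function theorem completes the proof. ∎

## 3 Dispersion relation

An *index* is a pair $\mathbf j=(\sigma,k)$ with $\sigma=\pm$ and $k\in\mathbb Z\setminus\{0\}$. We put $-\mathbf j=(-\sigma,-k)$. Let $v_{(+,k)}$ and $v_{(-,k)}$ be the $k$-th Fourier coefficients of $v$ and $\bar v$. Then $v_{-\mathbf j}=\overline{v_{\mathbf j}}$, and the linear flow is $\dot v_{\mathbf j}=-i\lambda(\mathbf j)v_{\mathbf j}$, where

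$$\lambda(\sigma,k)=\sigma\sqrt{|k|+\kappa}+\tfrac\gamma2\operatorname{sgn}k .$$

### 3.1 Resonances and small divisors

For a tuple $(\mathbf j_1,\dots,\mathbf j_p)$ write $\Lambda=\sum\lambda(\mathbf j_i)$ and $N=\max|k_i|$. The tuple is *closed* if $\sum k_i=0$. It is *trivial* if it splits into pairs $\{\mathbf j,-\mathbf j\}$.

**Lemma 2.** *Assume* (D).

1. *If $\Lambda\ne0$, then $|\Lambda|\ge c_pN^{-\tau_p}$.*
2. *If $\Lambda=0$, each value of $|k_i|$ occurs an even number of times. If also $p=2$, the tuple is trivial. If $p=4$, it is trivial or consists of $(\pm,n)$ and $(\pm,-m)$ with $n\neq m$ positive.*
3. *A closed tuple with $\Lambda=0$ is trivial if $p\le7$, or if the $|k_i|$ take at most two values.*

*Proof.* For $m\ge1$ let $\ell_{\sigma,m}$ be the number of entries $(\sigma,m)$ minus the number of entries $(-\sigma,-m)$. Then

$$\Lambda=\sum_{m\ge1}(\ell_{+,m}-\ell_{-,m})\sqrt{m+\kappa}+\frac\gamma2\sum_{m\ge1}(\ell_{+,m}+\ell_{-,m})=\sum_{m\ge0}a_m\sqrt{m+\kappa},$$

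with bounded integers $a_m$, of which at most $p+1$ are nonzero.

Suppose that some $a_m\ne0$. The product of $\sum\pm a_m\sqrt{m+\kappa}$ over all choices of signs for the nonzero terms is an integer polynomial in $\kappa$. Its degree is at most $2^p$ and its height is $O(N^{2^p})$. It is not the zero polynomial, because the radicals have distinct branch points. Each factor is $O(N^{1/2})$, so (D) gives $|\Lambda|\gtrsim N^{-\tau_p}$.

This proves the first assertion. It also shows that $\Lambda=0$ exactly when $\ell_{+,m}=\ell_{-,m}=:\ell_m$ for all $m$ and $\sum\ell_m=0$. In that case $p\ge2\sum|\ell_m|$, and the tuple is trivial exactly when every $\ell_m$ vanishes. The second assertion follows.

A closed tuple also satisfies $\sum m\ell_m=0$. If it is not trivial, at least three $\ell_m$ are then nonzero. Since $\sum|\ell_m|$ is even, $p\ge8$. ∎

## 4 Multilinear forms

A *form* of degree $p$ is an expression

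$$F(v)=\sum f(\mathbf j_1,\dots,\mathbf j_p)\,v_{\mathbf j_1}\cdots v_{\mathbf j_p}e^{i(k_1+\dots+k_p)\alpha}$$

with $f$ symmetric. It is *polynomially bounded* if $|f|\lesssim N^C$ for some $C$. A *scalar form* $M$ is one whose coefficient $m$ is supported on closed tuples. We write $dM[F]$ for $v\mapsto dM(v)[F(v)]$. The operator $\mathcal LF=dF[-i\Omega(D)v]$ multiplies the coefficients of $F$ by $-i\Lambda$.

Let $\varphi$ depend on a large integer $\xi$ and on finitely many indices of size at most $n$, where $n\ge1$. We say that $\varphi$ has an *expansion of order $d$* if for every $\rho>0$ there are $C,K$ such that

$$\varphi=\sum_{j\in\frac12\mathbb Z,\ -\rho<j\le d}c_j\xi^j+O(n^C\xi^{-\rho})\qquad(\xi\ge Kn^C),\tag{7}$$

where the $c_j=O(n^C)$ do not depend on $\xi$. The existence of an expansion is preserved by sums, products and shifts of $\xi$ by an integer of size $O(n)$.

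**Definition.** A form is *classical* if it is polynomially bounded and $f((\sigma_1,\pm\xi),\mathbf j_2,\dots,\mathbf j_p)$ has an expansion of some order.

A scalar form, depending on the parameter $s$, is *admissible of order $d$* if $|m|\lesssim N^{2s+C}$ and

$$\xi^{-2s}\,m\big((\sigma_1,\xi),(\sigma_2,-\xi-\ell),\mathbf j_3,\dots,\mathbf j_p\big),\qquad \ell=k_3+\dots+k_p,$$

has an expansion of order $d$. Here $K$, the $c_j$ and the implied constants may depend on $s$, but the exponents $C$ may not. Each estimate is required only for $s\ge C$.

The form is *balanced* if it is admissible of order $0$ and $c_0=0$ whenever $\sigma_1=\sigma_2$.

**Lemma 3.** *The Taylor terms $\mathcal N_q$ of $\mathcal N$ are classical and have purely imaginary coefficients.*

*Proof.* These terms are built from $v$ by conjugation, products, paraproducts, composition, and Fourier multipliers with expansions at $\pm\infty$. This includes the Taylor terms of the inverse change of variables. Each operation preserves polynomial bounds.

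Suppose one input has frequency $\pm\xi$ and the others are at most $n\ll\xi$. Every intermediate frequency is then $O(n)$ or $\pm\xi+O(n)$. So each paraproduct cutoff is independent of $\xi$, and expansions are preserved. The last claim follows from $\mathcal N\circ\iota=-\iota\circ\mathcal N$. ∎

**Lemma 4.** *Let $M$ be admissible of degree $p$.*

1. *If $F$ is classical and has zero mean, then $dM[F]$ is admissible of some order.*
2. *If $M$ has order $0$, then $|m|\lesssim N^{2s}n^C$, where $n$ is the third largest $|k_i|$ ($n=1$ if $p=2$). For large $s$, $M$ is a bounded multilinear form on $H^s$.*
3. *If $|M(v)|\lesssim\|v\|_{H^s}^p$ for all large $s$, then $M$ has order $0$.*

*Proof.* (1) The bound $N^{2s+C}$ is clear. Suppose two frequencies have size about $\xi$ and the others are at most $n\ll\xi$. If at most one large frequency is an input of $F$, the coefficient is a product of functions with expansions. If both are inputs of $F$, all entries of $m$ are $O(n)$. The coefficient is then bounded by

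$$n^{2s+C}\xi^C\le n^{2C+\rho}\xi^{2s-\rho}\qquad\text{if }2s\ge C+\rho,$$

so it belongs to the error in (7).

(2) For $N\lesssim n^C$ use $|m|\lesssim N^{2s+C}$, and otherwise use (7). In a closed tuple the two largest frequencies are comparable. We place those two factors in $\ell^2$ with weight $|k|^s$, and the others in $\ell^1$ with weight $|k|^C$. Young's inequality gives the bound for $s>C+1/2$.

(3) Polarization gives $|m|\lesssim\prod|k_i|^s$. Letting $\xi\to\infty$ with the other indices fixed shows that $c_j=0$ for $j>0$. ∎

### 4.1 The normal form step

**Lemma 5.** *Let $M$ be admissible of order $0$ and degree $p\in\{3,4,5\}$, with $m=0$ on trivial tuples. Define $m'=m/(i\Lambda)$ on nontrivial closed tuples and $m'=0$ elsewhere. The form $M'$ with coefficient $m'$ is balanced, and $\mathcal LM'=-M$.*

*Proof.* By Lemma 2, $m'$ is well defined and $|m'|\lesssim N^{2s+C}$. For $k_1=\xi$ and $k_2=-\xi-\ell$,

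$$\Lambda=\sigma_1\sqrt{\xi+\kappa}+\sigma_2\sqrt{\xi+\ell+\kappa}+\Lambda',\qquad \Lambda'=\sum_{i\ge3}\lambda(\mathbf j_i).$$

If $\sigma_1=\sigma_2$, then $1/\Lambda$ has an expansion of order $-1/2$, so $c_0=0$ for $m'$.

If $\sigma_1=-\sigma_2$, then $\Lambda-\Lambda'$ has an expansion of order $-1/2$. When $\Lambda'\ne0$ we have $|\Lambda'|\gtrsim n^{-\tau}$, and a geometric series gives an expansion of $1/\Lambda$ of order $0$.

Finally, $\Lambda'$ has at most three terms. By Lemma 2 it vanishes only if $p=4$ and $\mathbf j_3=-\mathbf j_4$. When $\sigma_1=-\sigma_2$ the whole tuple is then trivial, and $m'=0$. ∎

The next lemma prevents the loss of derivatives.

**Lemma 6.** *If $M$ is balanced of degree $p\ge2$ and $s$ is large, then for real $a,b$ and smooth $v$*

$$\big|dM(v)[T_bv_\alpha+iT_a|D|^{1/2}v]\big|\lesssim(\|a\|_{H^s}+\|b\|_{H^s})\|v\|_{H^s}^p .$$

*Proof.* Let $m_i$ be the coefficient $m$ with $k_i$ replaced by $k_i+l$. For $l+\sum k_i=0$, the coefficients of $\hat b(l)\prod v_{\mathbf j_i}$ and $\hat a(l)\prod v_{\mathbf j_i}$ are, up to a constant factor,

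$$\sum_i\mathbf 1_{2|l|<|k_i|}\,k_i\,m_i,\qquad \sum_i\mathbf 1_{2|l|<|k_i|}\,\sigma_i|k_i|^{1/2}m_i .$$

Let $N$ and $n$ be the largest and third largest of $|k_1|,\dots,|k_p|,\max(1,|l|)$. As in Lemma 4, it suffices to bound both sums by $N^{2s}n^C$. This is immediate if $N$ is bounded by a fixed power of $n$, times a constant.

Otherwise exactly two frequencies are large, and their sum is $O(n)$. If $l$ is one of them, all the cutoffs vanish. So let $k_1=\xi$ and $k_2=-\xi+O(n)$. The terms with $i\ge3$ are acceptable by Lemma 4. The coefficients $m_1$ and $m_2$ have the same signs and the same small entries. Hence both are equal to

$$\xi^{2s}\big(c_0+c_{-1/2}\xi^{-1/2}+O(n^C\xi^{-1})\big)$$

with the same $c_0$ and $c_{-1/2}$. Since $k_1+k_2=O(n)$, the first sum is $O(\xi^{2s}n^{C+1})$. The second is $(\sigma_1+\sigma_2)c_0\xi^{2s+1/2}+O(\xi^{2s}n^{C+1})$, and $(\sigma_1+\sigma_2)c_0=0$. ∎

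## 5 Long-time stability

### 5.1 Energy estimates

Let $\mathcal N_{\ge q}=\mathcal N-\sum_{q'<q}\mathcal N_{q'}$. By Proposition 1, both $\mathcal N_q$ and $\mathcal N_{\ge q}$ have the structure (6). Their coefficients $a,b$ have size $\|v\|_{H^s}^{q-1}$ in $H^s$, and their remainders have size $\|v\|_{H^s}^q$. Lemmas 4 and 6 therefore give, for every balanced $M$ of degree $p$ and small $v$,

$$|dM[\mathcal N_q]|+|dM[\mathcal N_{\ge q}]|\lesssim\|v\|_{H^s}^{p+q-1}.\tag{8}$$

By Lemmas 3 and 4, it follows that $dM[\mathcal N_q]$ is admissible of order $0$.

### 5.2 Three corrections and proof of Theorem 1

The energy $E_2=\sum|k|^{2s}|\hat v(k)|^2$ is balanced and real valued. It has real coefficients, and $\mathcal LE_2=0$. Let $p\in\{3,4,5\}$, and suppose that $E_2,\dots,E_{p-1}$ are balanced, real valued, and have real coefficients. Set

$$M_p=\sum_{q=2}^{p-1}dE_q[\mathcal N_{p+1-q}].$$

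This form is admissible of order $0$, and its coefficients are purely imaginary. It is real valued, so $m(-\mathbf j_1,\dots,-\mathbf j_p)=\overline{m(\mathbf j_1,\dots,\mathbf j_p)}$. A trivial tuple is a permutation of its negative. Its coefficient is thus both real and imaginary, and it vanishes.

Lemma 5 now gives a balanced form $E_p$ with $\mathcal LE_p=-M_p$. It is again real valued with real coefficients, so the induction continues.

Let $\mathcal E=E_2+E_3+E_4+E_5$. Only finitely many exponents have been used, and none depends on $s$. We choose $s_0$ large compared with all of them. For $s\ge s_0$ and small $v$, Lemma 4 gives $\mathcal E\approx\|v\|_{H^s}^2$. Along a smooth solution the terms of degree at most five in $d\mathcal E/dt$ cancel, and (8) gives

$$\Big|\frac{d\mathcal E}{dt}\Big|=\Big|\sum_{q=2}^5dE_q[\mathcal N_{\ge7-q}]\Big|\lesssim\|v\|_{H^s}^6\lesssim\mathcal E^3 .$$

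By (2) and Proposition 1, $\mathcal E\approx\mathcal H_s^2$ while $\mathcal H_s$ is small. A continuity argument yields $\mathcal H_s(t)\le C\epsilon$ for $|t|\le c\epsilon^{-4}$. Since $\psi_x=V+B\eta_x$, the solution stays in $\mathcal B$, and by (A) it exists on the whole interval. This proves Theorem 1. ∎

## 6 Growth of Sobolev norms

We return to the variables of (1). Surface particles follow the flow

$$X_t=\tilde V(t,X),\qquad X(0,\alpha)=\alpha,\qquad \tilde V=V-\gamma\eta .$$

### 6.1 Normal forms for the waves and the particles

Define $u_{\mathbf j}=\overline{u_{-\mathbf j}}$ by

$$\eta=\sum u_{\mathbf j}e^{ikx},\qquad \psi=-i\sum\lambda(\mathbf j)|k|^{-1}u_{\mathbf j}e^{ikx}.$$

The linear part of (1) is $\dot u_{\mathbf j}=-i\lambda(\mathbf j)u_{\mathbf j}$. By (B), the other Taylor terms are polynomially bounded forms. Their coefficients are imaginary, because (1) is invariant under $(\eta,\psi)(t,x)\mapsto(\eta,-\psi)(-t,-x)$.

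In this section we can afford to lose derivatives. We write $O_q$ for a map which, for each $r$, is bounded in $H^r$ by $C\|u\|_{H^{r'}}^q$, for some $r'$ and small $u\in H^{r'}$. Polynomially bounded forms of degree $q$ are $O_q$. This class of forms is closed under composition and, by Lemma 2, under division by nonzero frequency sums.

We remove the nonresonant monomials of degrees $2,\dots,7$ in the usual way. This gives a polynomial map $\Phi=\mathrm{id}+\Phi_2+\dots+\Phi_7$ with real, polynomially bounded coefficients. Let $z$ be the formal inverse of $\Phi$, truncated at degree seven and evaluated at $u$. Then $u=\Phi(z)+O_8$, and by Lemma 2

$$\dot z_{\mathbf j}=-i\big(\lambda(\mathbf j)+\nu_{\mathbf j}(I)\big)z_{\mathbf j}+Z^\sharp_{\mathbf j}(z)+O_8 .\tag{9}$$

The $\nu_{\mathbf j}$ are real polynomials in the actions $I_{\mathbf i}=|z_{\mathbf i}|^2$, without constant term and with polynomially bounded coefficients. The form $Z^\sharp$ has degree seven and collects the nontrivial eight-wave resonances.

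Fix positive integers $n\ne m$, and let $S$ be the set of indices with $|k|\in\{n,m\}$. By parts 2 and 3 of Lemma 2, $Z^\sharp(z)=0$ when $z$ is supported in $S$.

For the particles we substitute $x=\beta+\Xi(z)(\beta)$, where $\Xi=\Xi_1+\dots+\Xi_4$, and look for a new velocity $U=U_1+\dots+U_4$. Let $\mathcal D$ be $U\partial_\beta$ plus the derivative along the polynomial part of (9). In degree $q\le4$, the formal equation

$$\mathcal D(\beta+\Xi)=\tilde V(\Phi(z))(\beta+\Xi)$$

prescribes $U_q+\mathcal L\Xi_q$ in terms of the previous steps. We put the monomials with $\Lambda=0$ into $U_q$ and divide the others by $-i\Lambda$. By Lemma 2, $U_1=U_3=0$, and $U_2$ is a linear function of the actions. The actual trajectories then satisfy

$$\dot\beta=U_2(I)+U_4(z)(\beta)+O_5 .\tag{10}$$

Abbreviate the indices $(+,n),(-,n),(-,-m),(+,-m)$ by $1,2,3,4$, and let $\ell=2(n-m)$. For $z$ supported in $S$, Lemma 2 gives

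$$U_4=U_4^0(I)+2\operatorname{Re}\big(\mathsf C\,z_1z_2z_3z_4e^{i\ell\beta}\big)\tag{11}$$

for a constant $\mathsf C$. On such $z$ define the *detuning*

$$\Delta(I)=\ell\big(U_2+U_4^0\big)-(\nu_1+\nu_2+\nu_3+\nu_4).$$

It is a polynomial in $I_1,\dots,I_4$ without constant term. Let $\Delta_1$ be its linear part.

### 6.2 The resonant coefficient

**Lemma 7.** *If $(n,m)=(2L,6L)$ and $L$ is a large integer, then $\mathsf C\ne0$, and $\Delta_1$ has coefficients of both signs.*

*Proof.* The scaling $L^{-1}\eta(\sqrt Lt,Lx)$, $L^{-3/2}\psi(\sqrt Lt,Lx)$ multiplies the vorticity by $\sqrt L$. So we may take $(n,m)=(2,6)$ and assume that $\gamma$ is small and transcendental.

*The detuning.* The coefficients of $\Delta_1$ involve only single frequencies and three-wave divisors, and none of these vanishes at $\gamma=0$. The coefficients are therefore continuous at $\gamma=0$. There the resonant cubic terms, which do not depend on the choice of normal form, are given by the Zakharov–Dyachenko Hamiltonian $H^{(4)}_{ZD}$ [2, §1].

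In our normalization that formula says the following. A wave $a\cos(nx-\sqrt n\,t)$ contributes $\frac12n^{5/2}a^2$ to $\nu_{(+,n)}$. It contributes $kn^{3/2}a^2$ to $\nu_{(+,k)}$ when $|k|\ge n$ and $k\ne n$. Its contribution to $U_2$ is the Stokes drift $n^{3/2}a^2$. Since $\nu_{-\mathbf j}=-\nu_{\mathbf j}$, its contribution to $\Delta_1$ is

$$\Big(2(n-m)-\big(\tfrac12n+n-m-m\big)\Big)n^{3/2}a^2=\tfrac12n^{5/2}a^2 .$$

The reflected wave contributes the opposite amount. Thus $I_1$ and $I_2$ have coefficients of opposite signs for small $\gamma$.

*A recursion for $\mathsf C$.* Take $z$ supported in $S$, and let $\zeta=x+i\eta(x)$ with $x=\beta+\Xi$. Up to degree four we have the formal identities

$$\mathcal D\zeta+\gamma\operatorname{Im}\zeta=F(\bar\zeta),\qquad \operatorname{Re}\big[(\mathcal D^2\zeta+i)\bar\zeta_\beta\big]=0,\tag{12}$$

where $F$ has only positive frequencies. The second says that the pressure gradient is normal to the surface. For the first, solve $\psi=(e^{y|D|}\varphi)|_{y=\eta}$ degree by degree for a trigonometric polynomial $\varphi$. The function $\phi=e^{y|D|}\varphi$ is harmonic in the plane, and $\phi_x+i\phi_y=F(x-iy)$ with $F=2\Pi_+\varphi_x$.

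We work modulo the ideal generated by $\bar z_j$ and $z_j^2$ for $1\le j\le4$. The surviving monomials are $e_T=\prod_{j\in T}z_je^{ik_j\beta}$, where $T\subset\{1,2,3,4\}$. Let $k_T$ and $\lambda_T$ be the corresponding sums. Then $\mathcal De_T=-i\lambda_Te_T$ and $\mathcal D\beta=\mathsf Ce_{1234}$. Write

$$\zeta=\beta+iP,\qquad\bar\zeta=\beta-iQ,\qquad h=(P+Q)/2,\qquad F(\bar\zeta)=\sum_{k_T>0}F_Te_Te^{k_TQ},$$

and denote the coefficients of $e_T$ by subscripts. Only $T=1,2,12$ have $k_T>0$; for the others put $F_T=0$. Let $\mathsf K_T$ be the coefficient of $e_T$ in $\sum F_{T'}e_{T'}(e^{k_{T'}Q}-1)$, and let

$$\mathsf D_T=\sum_{T'\sqcup T''=T}(\lambda_{T'}^2k_{T''}+\lambda_{T''}^2k_{T'})P_{T'}Q_{T''},$$

the sum being over ordered pairs of nonempty sets. Then (12) reads

$$\lambda_TP_T+\gamma h_T+\mathsf C\,\mathbf 1_{T=1234}=F_T+\mathsf K_T,\qquad 2k_Th_T-\lambda_T^2(P_T-Q_T)=\mathsf D_T.\tag{13}$$

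For $k_T>0$, the conjugate of the first identity in (12) also gives $\lambda_TQ_T=\gamma h_T$. Put $d_T=\lambda_T^2-\gamma\lambda_T\operatorname{sgn}k_T-|k_T|$. For proper subsets $T$ we obtain

$$2d_Th_T=-\mathsf D_T\quad(k_T>0),\qquad 2d_Th_T=\mathsf D_T+2\lambda_T\mathsf K_T\quad(k_T<0).\tag{14}$$

These relations express $\mathsf C$ as a rational function, over $\mathbb Q$, of $\gamma$, $\sqrt{2+\kappa}$ and $\sqrt{6+\kappa}$. We show that this function is unbounded near $\gamma=1$.

*The pole.* At $\gamma=1$ the frequencies $\lambda_1,\dots,\lambda_4$ are $2,-1,-3,2$. No nonempty proper subset has $\lambda_T=0$. For $T=12,13,14,23,24,34,124,134,234$ the numbers $d_T$ are

$$-4,\ -4,\ 16,\ 8,\ -2,\ -12,\ 10,\ -8,\ -8 .$$

So all these coefficients stay bounded near $\gamma=1$. The remaining divisor is $d_{123}=4-2\gamma\lambda_4$. It vanishes at $\gamma=1$, but not identically.

Rescale the $z_j$ so that $(h_1,h_2,h_3,h_4)=(2,8,3,2)$. At $\gamma=1$, (13) and (14) give:

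| $T$ | $k$ | $\lambda$ | $\mathsf K$ | $\mathsf D$ | $h$ | $P$ | $Q$ | $F$ |
|---|---|---|---|---|---|---|---|---|
| 1 | 2 | 2 | 0 | 0 | 2 | 3 | 1 | 8 |
| 2 | 2 | −1 | 0 | 0 | 8 | 24 | −8 | −16 |
| 3 | −6 | −3 | 0 | 0 | 3 | 1 | 5 | 0 |
| 4 | −6 | 2 | 0 | 0 | 2 | −1 | 5 | 0 |
| 12 | 4 | 1 | −160 | 0 | 0 | 0 | 0 | 160 |
| 13 | −4 | −1 | 80 | −96 | 32 | −48 | 112 | 0 |
| 23 | −4 | −4 | −160 | 1344 | 164 | 81 | 247 | 0 |

For $T=123$ we have $k_T=\lambda_T=-2$, and

$$
\begin{aligned}
\mathsf K_{123}&=8(2\cdot247-4\cdot8\cdot5)-16(2\cdot112+4\cdot5)+160\cdot4\cdot5=1968,\\
\mathsf D_{123}&=16(3\cdot247+81)-2(24\cdot112+48\cdot8)=7008 .
\end{aligned}
$$

Thus $\mathsf D_{123}+2\lambda_{123}\mathsf K_{123}=-864\ne0$, and $|h_{123}|\to\infty$ as $\gamma\to1$. By (13), $P_{123}\sim\frac12h_{123}$ and $Q_{123}\sim\frac32h_{123}$.

For $T=1234$ we have $k_T=-8$ and $\lambda_T=0$. The term $\mathsf K_T$ does not involve the subset $123$, so it stays bounded, while

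$$\mathsf D_{1234}\sim-32\,(5P_{123}-Q_{123})\sim-32h_{123}.$$

Hence (13) gives $h_{1234}\sim2h_{123}$ and $\mathsf C\sim-2h_{123}$.

So $\mathsf C$ is meromorphic on the real line, algebraic over $\mathbb Q(\gamma)$, and not identically zero. Its zeros are algebraic numbers, as are the zeros of the divisors used above. Therefore $\mathsf C\ne0$ at every transcendental $\gamma$. ∎

### 6.3 Compression of the surface

**Proposition 8.** *There are $\varrho\ge r_0$, $c_0>0$ and, for each small $\mu$, trigonometric polynomial data of bounded degree with coefficients $O(\mu)$, with the following property. Suppose that the solution is smooth on $[0,T]$, where $T\le\mu^{-4.01}$, and that $\|(\eta,\psi)\|_{H^\varrho}\le\mu^{0.99}$ there. Then for some $\alpha_0$*

$$X_\alpha(t,\alpha_0)\le2e^{-c_0\mu^4t}\qquad(0\le t\le T).$$

*Proof.* Take $n,m$ from Lemma 7. Then $\Delta_1\not\equiv0$, and $\Delta_1$ vanishes at some $I^*\in(0,\infty)^4$. The implicit function theorem gives $I^0=\mu^2I^*+O(\mu^4)$ with $\Delta(I^0)=0$. Choose $z^0$ supported in $S$ with actions $I^0$, and take $u(0)=\Phi(z^0)$. Then $z(0)=z^0+O(\mu^8)$.

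Let $z^\perp$ be the part of $z$ outside $S$. We fix $r$ large enough to control the forms evaluated on $z^\perp$ below. We then fix $\varrho$ so that each $O_q$ term used is $O(\mu^{0.99q})$ in $H^r$.

The first term in (9) does not change $|z_{\mathbf j}|$. Hence

$$\|z^\perp\|_{H^r}\lesssim\mu^{6.93}T\le\mu^{2.92}.$$

Since $Z^\sharp$ vanishes when $z^\perp=0$, its components in $S$ are $O(\mu^8)$. For $1\le j\le4$ it follows that $\big|\frac d{dt}|z_j|\big|\lesssim\mu^{7.92}$, and so $I_j=I_j^0+O(\mu^{4.9})$.

Let $\theta=\ell\beta+\arg(\mathsf Cz_1z_2z_3z_4)$. We insert these bounds in (9)–(11), and use $\sum_{j=1}^4\lambda_j=0$ and $\Delta(I^0)=0$. This gives

$$\dot\theta=\varkappa\cos\theta+O(\mu^{4.9}),\qquad \frac d{dt}\log\beta_\alpha=-\varkappa\sin\theta+O(\mu^{4.9}),$$

where $\varkappa=2\ell|\mathsf C|(I^0_1I^0_2I^0_3I^0_4)^{1/2}$, so that $|\varkappa|\approx\mu^4$.

Choose the particle with $\theta(0)=\frac\pi2\operatorname{sgn}\varkappa$. This is a stable zero of $\varkappa\cos\theta$, so $\theta$ remains within $O(\mu^{0.9})$ of it. Then $\frac d{dt}\log\beta_\alpha\le-|\varkappa|/2$. Since $\partial_\beta\Xi=O(\mu^{0.99})$, the claim follows. ∎

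### 6.4 Short waves and proof of Theorem 2

The Taylor coefficient is $\mathfrak a=1+B_t+\tilde VB_x$. We may assume that $\frac12\le\mathfrak a\le2$ on $\mathcal B$.

**Proposition 9.** *Let $r\ge4r_0$, $\Gamma\ge1$ and $\epsilon'>0$. Let $(\eta,\psi)$ be a smooth solution in $\mathcal B$ on $[0,T]$, with $X_\alpha(T,\alpha_0)<1/\Gamma$. Along a sequence $N\to\infty$ there are smooth $f_N$, with $\|f_N\|_{H^{r+1/2}}\le\epsilon'$, having the following property. If the solutions $(\eta_N,\psi_N)$ with data $(\eta(0),\psi(0)+f_N)$ exist on $[0,T]$, stay in $\mathcal B$, and are bounded in $H^r$ uniformly in $N$, then*

$$\liminf_{N\to\infty}\|\eta_N(T)\|_{H^r}\ge\tfrac13\epsilon'(\Gamma/2)^r .$$

*Proof.* Implied constants here may depend on the fixed solution and on $T$, but not on $N$.

*The linearized equation.* For a variation $(\eta',\psi')$ put $\omega=\psi'-B\eta'$. The shape derivative formula $dG(\eta)[\eta']\psi=-G(\eta)(B\eta')-(V\eta')_x$ gives, as in [15, 3],

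$$\eta'_t+(\tilde V\eta')_x=G(\eta)\omega,\qquad \omega_t+\tilde V\omega_x+\mathfrak a\eta'=\gamma\partial_x^{-1}G(\eta)\omega .$$

Let $p=X_\alpha\,\eta'\circ X$, $q=\omega\circ X$ and $\mathsf A=(\mathfrak a\circ X)/X_\alpha$. With $q$ taken modulo constants,

$$p_t=\mathcal Gq,\qquad q_t=-\mathsf Ap+\gamma\partial_\alpha^{-1}\mathcal Gq,\tag{15}$$

where $\mathcal Gq=X_\alpha\,(G(\eta)(q\circ X^{-1}))\circ X$.

Conformal invariance gives $\mathcal Gq=g_\alpha\,(|D|(q\circ g^{-1}))\circ g$ for a smooth family $g(t,\cdot)$ of circle diffeomorphisms. Hence

$$(\mathcal G-|D|)q=\frac1\pi\partial_\alpha\int\log\frac{\sin\frac12(g(\alpha)-g(\alpha'))}{\sin\frac12(\alpha-\alpha')}\,q'(\alpha')\,d\alpha' ,$$

and this operator has a smooth kernel.

The norm $\mathsf E=\big(\int\mathsf Ap^2+q\,\mathcal Gq\big)^{1/2}$ is equivalent to the norm of $L^2\times\dot H^{1/2}$. When we differentiate $\mathsf E^2$, the cross terms cancel and the term in $\gamma$ integrates to zero. Only the bounded terms with $\mathsf A_t$ and $\mathcal G_t$ remain. Thus (15), with a source in $L^1_t(L^2\times\dot H^{1/2})$, satisfies a Gronwall estimate in $\mathsf E$.

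*An approximate solution.* Choose a real cutoff $\chi$ with $\|\chi\|_{L^2}=1$, supported in a short interval on which $X_\alpha(T)<1/\Gamma$. Define

$$\Theta=\int_0^t\sqrt{\mathsf A},\qquad\vartheta=\frac12\int_0^t\big(\sqrt{\mathsf A}\,\Theta_\alpha-\gamma\big),\qquad \mathsf m=\mathsf A^{1/4}\chi e^{i\vartheta},$$

$$q_\pm=\mathsf m\,e^{i(N\alpha\pm\sqrt N\Theta)},\qquad p_\pm=-(\partial_tq_\pm+i\gamma q_\pm)/\mathsf A .$$

By nonstationary phase, $\mathcal Gq_\pm=-i\partial_\alpha q_\pm+O(N^{-\infty})$. So the second equation in (15) holds up to $O(N^{-\infty})$.

In $\mathcal Gq_\pm-\partial_tp_\pm$ the terms of order $N$ cancel. Those of order $\sqrt N$ have amplitude

$$\pm\big(-2\mathsf A^{-1/2}\vartheta_t+\Theta_\alpha-\gamma\mathsf A^{-1/2}\big)\mathsf m=0 .$$

So the first equation holds up to $O(1)$ in $L^2$. The real pair $(p^a,q^a)=\frac12\operatorname{Re}(p_++p_-,q_++q_-)$ satisfies

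$$p^a=\sqrt N\,\mathsf A^{-1/4}\chi\sin(\sqrt N\Theta)\cos(N\alpha+\vartheta)+O(1),\qquad q^a(0)=\mathfrak a(0)^{1/4}\chi\cos N\alpha .$$

*The nonlinear error.* Let $\delta_N=\epsilon'N^{-r-1/2}$ and $f_N=\delta_Nq^a(0)$, with its mean removed. Then $\|f_N\|_{H^{r+1/2}}\le\epsilon'$ for large $N$.

The difference $d=(\eta_N-\eta,\psi_N-\psi)$ solves the linearized equation with a source. By (B), interpolation and the uniform $H^r$ bound, its $H^1$ norm is at most

$$C\|d\|_{H^{r_0}}^2\lesssim\|d\|_{L^2}^{3/2}\lesssim\min\big(\mathsf E(d),\mathsf E(d)^{3/2}\big).$$

Gronwall's inequality first gives $\mathsf E(d)\lesssim N^{-r}$. The source is then $O(N^{-3r/2})=O(\delta_N)$. A second application shows that the pair $(p,q)$ associated with $d$ differs from $\delta_N(p^a,q^a)$ by $O(\delta_N)$ in $\mathsf E$. Consequently

$$\eta_N(T)-\eta(T)=\delta_N\big(\sqrt N\,b_N+O_{L^2}(1)\big),$$

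where, at time $T$,

$$b_N\circ X=X_\alpha^{-1}\mathsf A^{-1/4}\chi\sin(\sqrt N\Theta)\cos(N\alpha+\vartheta).$$

Since $\Theta(T)>0$, averaging in $\sqrt N$ gives a sequence along which $\int\chi^2\sin^2(\sqrt N\Theta)\ge\frac13$. On the support of $\chi$ we have $X_\alpha^{-1}\mathsf A^{-1/2}\ge2^{-1/2}$. Hence $\|b_N\|_{L^2}\ge\frac13$ for large $N$ in this sequence.

On the support of $b_N$ the derivative of $X(T)^{-1}$ exceeds $\Gamma$. By nonstationary phase, the Fourier coefficients of $b_N$ with $|k|\le N\Gamma/2$ are $O(N^{-\infty})$. The smooth function $\eta(T)$ is $O(N^{-\infty})$ at the remaining frequencies. Projecting on $|k|>N\Gamma/2$ gives the stated bound. ∎

*Proof of Theorem 2.* Let $\delta=1/(200\varrho)$, $s_1=4\varrho$ and $r=s+1$. Take the data of Proposition 8 with $\mu=c_s\epsilon$, where $c_s$ is so small that $\mathcal H_s(0)\le\epsilon/2$.

These data are small in every fixed Sobolev norm, and $(V,B)$ is linear in $\psi$. So there is $c_s'>0$ such that adding to $\psi(0)$ any function of $H^{r+1/2}$ norm at most $\epsilon'=c_s'\epsilon$ keeps $\mathcal H_s(0)\le\epsilon$. We may assume $c_s'\le1$. Define $\Gamma$ and $T_*$ by

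$$\tfrac13c_s'(\Gamma/2)^r=2K,\qquad T_*=(c_0\mu^4)^{-1}\log(3\Gamma).$$

Then $T_*\le C\epsilon^{-4}\log K\le\mu^{-4.01}$ for small $\epsilon$.

Suppose that no smooth solution with $\mathcal H_s(0)\le\epsilon$ reaches $\mathcal H_s=K\epsilon$ by time $T_*$. Consider any such solution. As long as it lies in $\mathcal B$, the identity $\psi_x=V+B\eta_x$ gives $\|(\eta,\psi)\|_{H^r}\lesssim K\epsilon$, and (C) gives $\|(\eta,\psi)\|_{L^2}\lesssim\epsilon$. By interpolation,

$$\|(\eta,\psi)\|_{H^\varrho}\lesssim\epsilon K^{\varrho/r}\le\epsilon^{0.995}.$$

For small $\epsilon$ this norm is at most $\mu^{0.99}$. By continuity and (A), all these solutions exist on $[0,T_*]$ and satisfy these bounds there.

Proposition 8 now gives $X_\alpha(T_*,\alpha_0)<1/\Gamma$ for the unperturbed solution. Proposition 9 then gives $\liminf\|\eta_N(T_*)\|_{H^{s+1}}\ge2K\epsilon$, which contradicts our assumption. Hence some solution reaches $\mathcal H_s=K\epsilon$ at a time $T\le T_*$. ∎
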